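\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\GL}{\mathrm{GL}}
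\newcommand{\cInd}{\text{c-}\mathrm{Ind}}

\title{Lifting Modular Representations of Reductive $p$-adic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field with residue field $\F_q$. We show that every irreducible smooth $\ov{\F}_\ell$-representation of $G$ lifts to characteristic zero once the order of $q$ modulo $\ell$ exceeds a constant depending only on $\dim G$. There is no hypothesis on the type of $G$, the residue characteristic, or the depth. For the same primes, we show that parabolic induction decomposes as it does in characteristic zero, and that integral discrete series representations have irreducible reduction. The proof compares the local structure of an arbitrary banal block with one of finitely many algebras defined over rings of cyclotomic integers with $2$ inverted.
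\end{abstract}

\maketitle

\section{Introduction}\label{s: intro}

Let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$, let $G/F$ be a connected reductive group, and let $\ell\neq p$ be a prime. An irreducible smooth $\ov{\F}_\ell$-representation of $G(F)$ is said to \emph{lift} if it is the reduction of a stable lattice in an irreducible $\ov{\Q}_\ell$-representation. For a finite group, every irreducible representation lifts when $\ell$ does not divide the order of the group. The corresponding primes for $G(F)$ are the \emph{banal} primes of Vign\'eras \cite{Vig}, which are those dividing the pro-order of no compact subgroup. At non-banal primes lifting can fail, already for unitary groups in three variables \cite{Kur}.

At banal primes, Dat--Helm--Kurinczuk--Moss \cite{DHKM2} showed that all cuspidal representations lift. A basic problem is to decide what happens for the remaining irreducible representations. Within one Bernstein block, a spreading out argument gives lifts for all but finitely many $\ell$. However, there are infinitely many blocks, so this argument does not produce a single prime at which all irreducible representations of $G(F)$ lift. Our main theorem shows that all but finitely many primes have this property, with a bound that is uniform in $G$ and $F$.

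\begin{theorem}\label{thm: main}
For each $d\geq 1$ there is a constant $C(d)$ with the following property. Let $G$ be a connected reductive group of dimension at most $d$ over any non-archimedean local field $F$, and let $\ell\neq p$ be a prime such that the order of $q$ in $\F_\ell^\times$ is greater than $C(d)$. Then every irreducible smooth $\ov{\F}_\ell$-representation of $G(F)$ lifts.
\end{theorem}

Earlier work on non-cuspidal representations concerns particular families of groups. Lifting theorems at banal primes are stated by M\'inguez--S\'echerre \cite{MS} for inner forms of $\GL_n$, and by Droschl \cite{Dro} for symplectic, split orthogonal and unramified unitary groups. These rest on classifications specific to those groups, and we do not use them.

We prove a more precise statement. For an irreducible cuspidal representation $\sigma$ of a Levi subgroup $M$, and a Levi subgroup $L\supset M$, write $\Irr(L,\sigma)$ for the set of irreducible subquotients of the normalized parabolic induction of $\sigma$ to $L$.

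\begin{theorem}\label{thm: bijection}
Let $G$ and $\ell$ be as in Theorem \ref{thm: main}, and let $\ov\sigma$ be an irreducible cuspidal $\ov{\F}_\ell$-representation of a Levi subgroup $M$. Then $\ov\sigma$ has a lift $\sigma$ such that, for every Levi subgroup $M\subset L\subset G$, the members of $\Irr(L,\sigma)$ have irreducible reduction, and reduction is a bijection
\[ \Irr(L,\sigma)\xrightarrow{\ \sim\ }\Irr(L,\ov\sigma). \]
\end{theorem}

Let us outline the proof. A banal block is the module category of an algebra $\mc H$ built from intertwining operators. We complete $\mc H$ at a lift of the cuspidal support that satisfies the same coincidences as its reduction. After rescaling the intertwining operators, the completion remembers only a finite amount of data: a finite group acting on a lattice, the orders of vanishing of Harish-Chandra's $j$-functions, and some roots of unity of bounded order. In particular it forgets $q$ and the depth. This leaves finitely many algebras (Theorem \ref{thm: finitelist}), and to these we can apply spreading out.

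The existence of a suitable lift is an arithmetic matter. We need the zeros of the $j$-functions to be powers of $q$, up to roots of unity, with exponents in a fixed finite set. This is part of a conjecture of Lusztig on Hecke algebra parameters, known for most simple groups by Solleveld \cite{SolP} and under tameness hypotheses by Ohara \cite{Oha}. Since we need it for all groups, we give a uniform argument in \S\ref{s: zeros}. Its main inputs are the description of $K_0$ by Dat \cite{Dat00} and Bartels--L\"uck \cite{BL}, and the integrality criterion of \cite{DHKM1}. The latter is proved using the excursion operators of Fargues--Scholze \cite{FS}.

For discrete series no choice of lift is needed, and we obtain a result in the opposite direction.

\begin{theorem}\label{thm: discrete}
Let $G$ and $\ell$ be as in Theorem \ref{thm: main}, and identify $\ov{\Q}_\ell$ with $\C$. Then every integral, essentially square-integrable irreducible representation of $G(F)$ has irreducible reduction.
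\end{theorem}

\begin{remark}
We do not compute $C(d)$. For a given group, our theorems say nothing about the finitely many banal primes modulo which $q$ has order at most $C(d)$.
\end{remark}

Several of the techniques have precedents. Over $\C$, the description of $\mc H$ by intertwining operators is due to Heiermann \cite{Hei11} and Solleveld \cite{SolE}. The simplification of Hecke algebras by completion goes back to Lusztig \cite{Lus}, and the disappearance of $q$ is familiar in type $A$ from Brundan--Kleshchev \cite{BK}. We indicate other sources where they are used.

In \S\ref{s: background} we collect the results that we quote, and in \S\ref{s: zeros} we locate the zeros of the $j$-functions. In \S\ref{s: blocks} we study $\mc H$ and its completions. Theorems \ref{thm: main} and \ref{thm: bijection} are proved in \S\ref{s: proof}. In \S\ref{s: applications} we treat parabolic induction and prove Theorem \ref{thm: discrete}.

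\section*{Conventions and Notations}

We write $q=p^f$ and fix a uniformizer $\varpi$ of $F$. We use the same letter for an algebraic group and its $F$-points. The integer $d\geq\dim G$ is fixed, and \emph{bounded} means bounded in terms of $d$ alone, except when we speak of bounded functions or operators.

Put $E=\ov{\Q}_\ell$, $\cO=\ov{\Z}_\ell$ and $k=\cO/\mf m=\ov{\F}_\ell$. We fix an isomorphism $E\simeq\C$, so that the rational powers of $q$ are units of $\cO$. All representations are smooth and all lattices are admissible. The functors $i_P$ and $r_P$ are normalized parabolic induction and restriction. Haar measures are chosen so that open pro-$p$ subgroups have volume a power of $p$. For $N\geq 1$ we set
\[ \Gamma_N=\{\zeta q^{i/N} : \zeta^N=1,\ i\in\Z,\ |i|\leq N^2\}\subset\cO^\times. \]
This is a finite set, and $\Gamma_N\subset\Gamma_{N'}$ if $N\mid N'$.

\section{Cuspidal Representations and Intertwining Operators}\label{s: background}

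\subsection{Levi subgroups}
Let $M\subset G$ be a Levi subgroup, $A_M$ its maximal split central torus, and $M^\circ$ the common kernel of its unramified characters. We write the lattice $Y=M/M^\circ$ multiplicatively. The group $Z_M=\{\lambda(\varpi):\lambda\in X_*(A_M)\}$ embeds in $Y$ with finite index $n_M$. The group $W(M)=N_G(M)/M$ acts faithfully on $Y$ and preserves $Z_M$.

Let $\mc P$ be the set of parabolic subgroups with Levi factor $M$, and let $\Phi$ be the set of reduced roots of $A_M$, taken up to sign. We regard $\mc P$ as a set of chambers and $\Phi$ as the set of walls. The action of $W(M)$ on $\mc P$ is free. For $\alpha\in\Phi$, let $M_\alpha$ be the corresponding Levi subgroup in which $M$ is maximal, and let $y_\alpha$ generate $(M\cap M_\alpha^\circ)/M^\circ$. It is a primitive element of $Y$.

Suppose that $P$ and $wP$ are separated only by the wall $\alpha$. Then $w$ is the non-trivial element of $N_{M_\alpha}(M)/M$. It inverts $y_\alpha$ and acts trivially on $Y/y_\alpha^{\Z}$.

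\begin{lemma}\label{lem: bounded}
As $F$, $G$ and $M$ vary, the lattice $Y$, together with $Z_M$, $W(M)$, the elements $y_\alpha^{\pm1}$ and the weights of $A_M$ on $\mathrm{Lie}(G)$, falls into finitely many isomorphism classes. Moreover, $\ell$ is banal for $G$ if the order of $q$ modulo $\ell$ exceeds a bounded constant.
\end{lemma}
\begin{proof}
Choose a maximal $F$-torus of $M$. By the Jordan--Zassenhaus theorem, there are finitely many possibilities for the root datum of $G$ with its Galois action and the subset of roots of $M$. These leave finitely many possibilities for $W(M)$, and for $Y$, which lies between $X_*(A_M)$ and the dual of $X_F^*(M)$.

The group $G$ splits over an extension of bounded degree, so it embeds in $\GL_n$ over $F$ with $n$ bounded. Hence every non-banal prime divides $p\prod_{i\leq n}(q^i-1)$.
\end{proof}

We call an irreducible cuspidal $E$-representation $\sigma$ of $M$ \emph{normalized} if $Z_M$ acts trivially. Its central character then has finite order, so $\sigma$ is unitary and has a stable lattice $\sigma_{\cO}$ \cite[II.4]{Vig}. Put
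\[ R=\cO[Y],\qquad \mc K=\Frac(R),\qquad \Sigma=\sigma_{\cO}\otimes_{\cO}R\simeq\cInd_{M^\circ}^M(\sigma_{\cO}), \]
where $M$ acts on $R$ by the tautological character.

\subsection{Integrality and banal blocks}
We use two results of Dat--Helm--Kurinczuk--Moss.

\begin{theorem}[{\cite{DHKM1}}]\label{thm: integrality}
For any $\ell\neq p$, an irreducible $E$-representation of $G$ is integral if and only if its cuspidal support is integral.
\end{theorem}

\begin{theorem}[{\cite[\S4]{DHKM2}}]\label{thm: banal}
Suppose that $\ell$ is banal for $G$, and hence for its Levi subgroups.
\begin{enumerate}
\item Integral irreducible cuspidal $E$-representations of $M$ have irreducible reduction, and every irreducible cuspidal $k$-representation of $M$ arises in this way.
\item The representation $\Sigma$ is projective. For $P\in\mc P$, the representation $i_P\Sigma$ is a finitely generated projective generator of a direct factor of $\Rep_{\cO}(G)$. This factor depends only on the inertial class of $(M,\sigma)$.
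\end{enumerate}
\end{theorem}

\subsection{Intertwining operators}\label{ss: intertwiners}
For $P,Q\in\mc P$, integration over $U_Q\cap U_{\ov P}$ defines, by rational continuation, a $\mc K$-linear intertwining operator
\[ J_{Q|P}: i_P(\Sigma\otimes_R\mc K)\to i_Q(\Sigma\otimes_R\mc K), \]
see \cite[\S IV]{Wal}. There are non-zero functions $j_\alpha\in E(y_\alpha)$ such that, up to a power of $p$,
\begin{equation}\label{eq: JJ}
J_{Q'|Q}J_{Q|P}=\Big(\prod_\alpha j_\alpha\Big)J_{Q'|P}.
\end{equation}
The product is over the walls that separate $Q$ from both $P$ and $Q'$. The function $j_\alpha$ can be computed inside $M_\alpha$.

Suppose now that $G$ is semisimple and $P=MU$ is maximal, so that there is a single function $j$. Let $z$ be the generator of $Z_M$ that contracts $U$, and let $y$ be the generator of $Y$ with $z=y^{n_M}$. The number $n_\sigma$ of unramified characters fixing $\sigma$ divides $n_M$. The following is due to Harish-Chandra and Silberger, see \cite[\S5.4]{Sil79}, \cite{Sil80} and \cite[Proposition 4.1]{Hei04}.

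\begin{theorem}\label{thm: silberger}
Suppose that $j$ is not constant. Then $W(M)=\{1,s\}$, and $\sigma$ has an unramified twist $\sigma_1$, fixed by $s$, with the following properties. Write $\sigma_t$ for the class of $\sigma_1\otimes\chi$, where $t=\chi(y)^{n_\sigma}$.
\begin{enumerate}
\item There are real numbers $c>0$, $a>1$ and $b\geq1$ such that
\begin{equation}\label{eq: j}
j(t)=c\,\frac{(1-at)(1-t/a)(1+bt)(1+t/b)}{(1-t^2)^2}.
\end{equation}
\item The operators $J_{\ov P|P}$ and $J_{P|\ov P}$ are regular away from $t=\pm1$.
\item If $j(t)=0$, then $i_P\sigma_t$ has two irreducible constituents, whose images under $r_P$ are $\sigma_t$ and $\sigma_{1/t}$.
\item The representation $i_P\sigma_t$ is unitarizable for $1\leq t<a$ and for $-b<t\leq-1$.
\end{enumerate}
\end{theorem}

Since $s$ inverts $z$, the element $z$ acts on $\sigma_1$ by a sign. It therefore acts on $\sigma_t$ by $\pm t^{n_M/n_\sigma}$.

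We also recall some facts from \cite[\S4]{Cas}. Let $K\subset G$ be a compact open subgroup with an Iwahori factorization $K_{\ov U}K_MK_U$ and idempotent $e_K$. Call $m\in M$ \emph{contracting} if $mK_Um^{-1}\subset K_U$ and $m^{-1}K_{\ov U}m\subset K_{\ov U}$, and put $T_m=e_Kme_K$. For admissible $V$, the projection $V^K\to (V_U)^{K_M}$ to the unnormalized Jacquet module is surjective. For contracting $m$, it intertwines $T_m$ with $e_{K_M}me_{K_M}$, and $T_{zm}=T_zT_m=T_mT_z$. Finally, $T_z$ is nilpotent on its kernel. It follows that
\begin{equation}\label{eq: casselman}
\tr(T_{zm}\mid V)=\tr(e_{K_M}zm\,e_{K_M}\mid V_U)
\end{equation}
for contracting $m$, and that the non-zero eigenvalues of $T_z$ on $V^K$ are the eigenvalues of $z$ on $(V_U)^{K_M}$.

\section{The Zeros of the $j$-Function}\label{s: zeros}

The goal of this section is the following proposition, which concerns only complex representations.

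\begin{proposition}\label{prop: zeros}
There is an integer $N$ depending only on $d$ such that, for every normalized $\sigma$ and every $\alpha\in\Phi$,
\[ j_\alpha=c_\alpha\, y_\alpha^{n}\prod_{\theta\in\Gamma_N}(y_\alpha-\theta)^{n_\theta} \]
with $c_\alpha\in\C^\times$, $n\in\Z$ and $-2\leq n_\theta\leq1$.
\end{proposition}

In the next three lemmas we are in the situation of Theorem \ref{thm: silberger}.

\subsection{Rationality}
The relation between formal degrees and residues in the next proof is a rank one case of the results of \cite{Hei04}. We derive it directly because we also need the total mass of the block.

\begin{lemma}\label{lem: rational}
The numbers $a^2$ and $b^2$ are rational.
\end{lemma}
\begin{proof}
Let $d\pi$ be the Plancherel measure, and define a measure on $\C^\times$ by
\[ \nu=\int\sum_t\,[r_P\pi:\sigma_t]\,\delta_t\ d\pi. \]
By the Plancherel formula \cite{Wal} and Casselman's criterion for square-integrability,
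\[ \nu=\frac{\kappa}{j(t)}\frac{dt}{2\pi i t}\Big|_{|t|=1}+\sum_{0<|\theta|<1}D_\theta\,\delta_\theta . \]
Here $\kappa>0$, the sum is finite, and each $D_\theta$ is a sum of formal degrees. Formal degrees are rational, by the formula of Schneider--Stuhler \cite{SS}, proved in full generality by Meyer \cite{Mey}. Hence $D_\theta\in\Q$.

The total mass of $\nu$ is also rational. Indeed, $X=i_{\ov P}(\Sigma\otimes_{\cO}\C)$ is finitely generated and projective, and second adjointness gives
\[ \int\dim\Hom_G(X,\pi)\,d\pi=n_\sigma\,\nu(\C^\times). \]
By \cite{BL}, the Grothendieck group of finitely generated projective complex representations is generated by the $\cInd_K^G\rho$, with $K$ compact open and $\rho$ irreducible. For such a representation the integral equals $\dim\rho/\vol(K)\in\Q$.

Next we claim that $\int t^n\,d\nu=0$ for all large $n$. For $0\leq i<n_M/n_\sigma$, choose $\varphi_i\in C_c^\infty(M)$ with trace $t^i$ on $\sigma_t$ and trace zero on the irreducible representations in other inertial classes. Such a function is obtained by applying an element of the Bernstein center to the idempotent of a small compact open subgroup. Choose $K$ so that $\varphi_i$ is bi-invariant under $K_M$. For large $r$, the set $z^{r-1}\operatorname{supp}(\varphi_i)$ consists of contracting elements. By \eqref{eq: casselman}, there is then a function $\psi$ supported on $Kz^r\operatorname{supp}(\varphi_i)K$ such that
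\[ \tr\pi(\psi)=\tr\,(r_P\pi)(z^r\varphi_i) \]
for all irreducible $\pi$. For large $r$ this support does not contain $1$. The Plancherel formula gives $0=\psi(1)=\pm\int t^{i+rn_M/n_\sigma}d\nu$, which proves the claim.

Since $j(0)=c\neq0$, the residue theorem now gives
\[ \sum_{0<|\theta|<1}\Big(D_\theta+\Res_{t=\theta}\frac{\kappa\,dt}{t\,j(t)}\Big)\theta^n=0\qquad(n\gg0). \]
So each coefficient vanishes. The same computation with $n=0$ then gives $\nu(\C^\times)=\kappa/c$. Computing the residues at $1/a$ and $-1/b$ from \eqref{eq: j} and dividing by $\kappa/c$, we find that
\[ \frac{(a^2-1)b}{(a+b)(ab+1)}\qquad\text{and}\qquad\frac{(b^2-1)a}{(a+b)(ab+1)} \]
are rational. (The second number is zero if $b=1$.) Their sum is $(ab-1)/(ab+1)$ and their difference is $(a-b)/(a+b)$. Hence $ab$ and $a/b$ are rational.
\end{proof}

\subsection{Integrality}
The next argument uses the link between exponents and integrality found by Dat \cite{Dat05}.

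\begin{lemma}\label{lem: ppower}
The numbers $a^2$ and $b^2$ are powers of $p$, and $a,b\leq\delta_P(z)^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\ell'\neq p$ be any prime and identify $\C$ with $\ov{\Q}_{\ell'}$. We show that the zeros of $j$ are units. They are stable under inversion, so it suffices to show that an integral zero $t$ is a unit. Let $\pi$ be the constituent of $i_P\sigma_t$ with $r_P\pi=\sigma_t$.

Let $P=P_1,\dots,P_r$ be the maximal parabolic subgroups containing a fixed minimal one, with contracting central elements $z=z_1,\dots,z_r$ in their standard Levi factors. If $r_{P_i}\pi\neq0$, then $P_i$ is conjugate to $P$ or to $\ov P=sP$, and so $i=1$. Take $K$ with an Iwahori factorization for all standard parabolic subgroups. The operators $T_{z_i}$ on $\pi^K$ commute, and their eigenvalues are either $0$ or $\pm\delta_P(z)^{1/2}t^{n_M/n_\sigma}$. These are integral. Hence the operators $T_{z'}$ form an $\ell'$-adically bounded set, as $z'$ runs over the monoid $Z^+$ generated by the $z_i$.

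By the Cartan decomposition, $G=\Omega Z^+\Omega$ with $\Omega$ compact. So every matrix coefficient of $\pi$ is $\ell'$-adically bounded. The representation $\pi$ is defined over a finite extension of $\Q_{\ell'}$ \cite[II.4]{Vig}. Embed it in the space of functions on $G$ by matrix coefficients. The functions with integral values then form a stable lattice. By Theorem \ref{thm: integrality}, $\sigma_t$ is integral, and so $t$ is a unit. Together with Lemma \ref{lem: rational}, this proves the first assertion.

On a unitary representation, $T_z$ has norm at most $1$. By Theorem \ref{thm: silberger} (4), we get $\delta_P(z)^{1/2}|t|^{n_M/n_\sigma}\leq1$ for $1\leq t<a$ and for $-b<t\leq -1$. The second assertion follows.
\end{proof}

\subsection{A congruence}
To obtain a bound independent of $f$, we have to pass from powers of $p$ to powers of $q$. We use a fixed point congruence of the kind underlying the Brauer homomorphism (cf.\ \cite{TV}). Write $z=\lambda(\varpi)$, and let $B\geq6$ be a bounded integer exceeding the absolute values of the weights of $\lambda$ on $\mathrm{Lie}(G)$.

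\begin{lemma}\label{lem: qpower}
If $f>B$, then $a^2$ and $b^2$ are powers of $q$.
\end{lemma}
\begin{proof}
By Zsigmondy's theorem, there is a prime $\ell'$ modulo which $p$ has order exactly $f$. Then $\ell'>B$, and $F$ contains a root of unity $\zeta$ of order $\ell'$. Conjugation by $\gamma=\lambda(\zeta)$ fixes no element of $U$ or $\ov U$ other than $1$. In this proof we take coefficients in $\ov{\Z}_{\ell'}$ and form $\Sigma$ from a lattice in $\sigma_1$, so that $t=y^{n_\sigma}$.

Let $\psi$ be a locally constant, compactly supported function on $\ov U$ with values in this lattice, invariant under conjugation by $\gamma$. We claim that
\begin{equation}\label{eq: smith}
\int_{\ov U}\psi\equiv v\,\psi(1)\pmod{\ell'},
\end{equation}
where $v$ is a power of $p$ independent of $\psi$. Choose a $\gamma$-stable compact open subgroup $\ov U_0$ under which $\psi$ is right invariant. Since $\ov U_0$ is pro-$p$, a $\gamma$-stable coset of $\ov U_0$ contains a fixed point. So $\gamma$ permutes the non-trivial cosets freely, which gives \eqref{eq: smith} with $v=\vol(\ov U_0)$. Applying this to characteristic functions of subgroups shows that $v$ modulo $\ell'$ does not depend on $\ov U_0$. The same holds for $U$, with a constant $v'$.

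Let $\varphi\in i_P\Sigma$ and $g\in G$, and write $\varphi(\ov ug)=\sum_n\psi_n(\ov u)y^n$. The Iwasawa projection $\ov U\to Y$ is proper and its image lies in a half-line. So each $\psi_n$ has compact support, and $\sum_n(\int\psi_n)y^n$ is the Laurent expansion of $(J_{\ov P|P}\varphi)(g)$ in the domain of convergence. Its coefficients are integral. By Theorem \ref{thm: silberger} (2), it follows that $\Delta J_{\ov P|P}\varphi\in i_{\ov P}\Sigma$, where $\Delta$ is a sufficiently large power of $1-t^2$.

The element $\gamma\in M^\circ$ is central in $M$ and acts on $\Sigma$ by a scalar $\xi$. Suppose that $\gamma\varphi=\xi\varphi$. Then $\varphi(\gamma\ov u\gamma^{-1})=\varphi(\ov u)$, so \eqref{eq: smith} gives
\[ (\Delta J_{\ov P|P}\varphi)(1)\equiv v\Delta\,\varphi(1)\pmod{\ell'}. \]
The function $\Delta J_{\ov P|P}\varphi$ is again a $\xi$-eigenvector of $\gamma$. Repeating the argument with $J_{P|\ov P}$, we get
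\[ \Delta^2j\,\varphi(1)\equiv vv'\Delta^2\varphi(1)\pmod{\ell'}. \]
We can take $\varphi$ supported on $P\ov U_0$ and constant on $\ov U_0$, with value any primitive vector of the lattice. Hence, in $\ov{\F}_{\ell'}[t]$,
\[ c(1-at)(1-t/a)(1+bt)(1+t/b)=vv'(1-t^2)^2. \]
So $a^2\equiv b^2\equiv1\pmod{\ell'}$. These numbers are powers of $p$, and $p$ has order $f$ modulo $\ell'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: zeros}]
Let $G'$ be the derived group of $M_\alpha$, and let $M'=M\cap G'$. The restriction $\sigma|_{M'}$ is cuspidal and trivial on $Z_{M'}$, so it is a direct sum of normalized representations. Let $\sigma'$ be one of them. Restriction to $G'$ commutes with parabolic induction and with the integrals defining the intertwining operators. So the value of $j_\alpha$ at $\chi$ is the value of the $j$-function of $\sigma'$ at $\chi|_{M'}$.

If this function is constant, there is nothing to prove. Otherwise it is given by \eqref{eq: j}. By Lemma \ref{lem: bounded} and the remark after Theorem \ref{thm: silberger}, we have $t=\zeta y_\alpha^n$, where $n\neq0$ is bounded and $\zeta$ is a root of unity of bounded order. By Lemmas \ref{lem: ppower} and \ref{lem: qpower}, the numbers $a^2$ and $b^2$ are integral powers of $q^{1/B!}$, whether or not $f>B$. The exponents are bounded because $\delta_P(z)$ is a bounded power of $q$. The proposition follows.
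\end{proof}

From now on we fix $N$ as in Proposition \ref{prop: zeros}, divisible by $2n_M|W(M)|$ for all $(G,M)$ with $\dim G\leq d$.

\section{The Local Structure of a Banal Block}\label{s: blocks}

In this section $\ell$ is banal and does not divide $N$, and $\sigma$ is normalized. Put
\[ \Pi=\bigoplus_{P\in\mc P}i_P\Sigma,\qquad \mc H=\End_G(\Pi). \]
The algebra $\mc H$ contains $R$ and the projections $1_P$ onto the summands. By Theorem \ref{thm: banal}, the functor $\Hom_G(\Pi,-)$ identifies the block of $(M,\sigma)$ with the category of right $\mc H$-modules.

\subsection{A basis}
Let $\mc W$ be the set of pairs $\gamma=(w,\chi)$, where $w\in W(M)$ and $\chi$ is an unramified character with ${}^w\sigma\simeq\sigma\otimes\chi$. Such a $\chi$ is trivial on $Z_M$. The formula $\gamma(y)=\chi(wy)^{-1}wy$ identifies $\mc W$ with a group of automorphisms of $R$. Its order is prime to $\ell$, and it acts faithfully on $k[Y]$.

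The reductions of cuspidal representations are irreducible, so we can choose an isomorphism of lattices $\phi_\gamma:{}^w\sigma_{\cO}\to\sigma_{\cO}\otimes\chi$. Then $\phi_\gamma\otimes\gamma:{}^w\Sigma\to\Sigma$ is an isomorphism, and
\begin{equation}\label{eq: cusphom}
\Hom_M({}^w\Sigma,\Sigma)=\Hom_{M^\circ}({}^w\sigma_{\cO},\sigma_{\cO})\otimes_{\cO}R=\bigoplus_{\gamma=(w,\chi)}R\cdot(\phi_\gamma\otimes\gamma).
\end{equation}
For the second equality, decompose $\Hom_{M^\circ}({}^w\sigma_{\cO},\sigma_{\cO})$ into eigenspaces for $Y/Z_M$, whose order is invertible in $\cO$.

Choose a representative $\dot w$ of $w$, and set $(\rho_\gamma\varphi)(g)=(\phi_\gamma\otimes\gamma)\varphi(\dot w^{-1}g)$. This defines a unit $\rho_\gamma\in\mc H$ which carries $i_P\Sigma$ to $i_{wP}\Sigma$ and satisfies $\rho_\gamma r=\gamma(r)\rho_\gamma$ for $r\in R$. Up to factors in $R^\times$, we have $\rho_{\gamma'}\rho_\gamma1_P=\rho_{\gamma'\gamma}1_P$ and $\rho_\gamma J_{Q|P}=J_{wQ|wP}\rho_\gamma$.

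Let $\mc G$ be the groupoid with objects $\mc P$ and one arrow $g=(Q,\gamma,P)$ from $P$ to $Q$ for each $\gamma\in\mc W$. Composition is given by multiplication in $\mc W$. The \emph{length} of $g$ is the number of walls between $wP$ and $Q$, and it is subadditive. Put $u_g=J_{Q|wP}\,\rho_\gamma1_P$. By \eqref{eq: JJ}, composable arrows satisfy
\begin{equation}\label{eq: cocycle}
u_{g'}u_g=\omega(g',g)\,u_{g'g},
\end{equation}
where $\omega(g',g)$ is an element of $R^\times$ times a product of distinct $j_\alpha$. The product is empty when the lengths add.

We call a family $(b_g)$, indexed by the arrows, \emph{triangular} if $b_g$ is a unit multiple of $u_g$ plus a $\mc K$-linear combination of the $u_{g'}$, where $g'$ has the same source and target as $g$ and smaller length.

\begin{proposition}\label{prop: basis}
We have $\mc K\otimes_R\mc H=\bigoplus_g\mc Ku_g$. The algebra $\mc H$ contains a triangular family, and every triangular family in $\mc H$ is a basis of $\mc H$ as a left $R$-module. In particular, $R^{\mc W}$ is central in $\mc H$.
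\end{proposition}
\begin{proof}
We have $1_Q\mc H1_P=\Hom_M(r_Qi_P\Sigma,\Sigma)$. The geometric lemma filters $r_Qi_P\Sigma$ by the double cosets in $P\backslash G/Q$. As $\Sigma$ is cuspidal, only the cosets $P\dot w^{-1}Q$ with $w\in W(M)$ contribute. Their graded pieces are the ${}^w\Sigma$, which are projective, so the filtration splits. Thus $1_Q\mc H1_P$ is filtered by support, with graded pieces \eqref{eq: cusphom}. The same holds with target $\Sigma\otimes_R\mc K$, after tensoring the graded pieces with $\mc K$.

By the integral formula for $J_{Q|wP}$, the element $u_g$ is supported on the closure of $P\dot w^{-1}Q$, and its class in the corresponding graded piece is $\phi_\gamma\otimes\gamma$, up to a unit. Choose $a_g\in\mc H$ supported on the same closure and having the same class. Then $(a_g)$ is an $R$-basis of $\mc H$, and the matrix expressing it in terms of $(u_g)$ is unitriangular for the closure order. This proves the first assertion. A triangular family in $\mc H$ has unit determinant with respect to $(u_g)$, hence with respect to $(a_g)$, so it is a basis.

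It remains to construct one. If $g$ has length zero, take $b_g=u_g$. Suppose that $g=(Q,1,P)$ has length one. The closure of $PQ$ is the parabolic subgroup generated by $P$ and $Q$. Any other contributing double coset in it has $wP=Q$, so we can take $b_g=a_g$. An arbitrary arrow is a composite of arrows of these two kinds whose lengths add, and we take the corresponding product.
\end{proof}

The next lemma is a form of generic irreducibility modulo $\ell$ (cf.\ \cite{Dat05}). We include a short proof for banal primes.

\begin{lemma}\label{lem: unit}
The constant $c_\alpha$ of Proposition \ref{prop: zeros} lies in $\cO^\times$.
\end{lemma}
\begin{proof}
We may assume that $G=M_\alpha$. Let $R'$ be the localization of $R$ at $\mf mR$. The module $R'\otimes_R\mc H$ is stable under right multiplication by $R$, and $u_gr=\gamma(r)u_g$. The automorphisms $\gamma$ remain distinct modulo $\mf m$. Hence $R'\otimes_R\mc H$ is the direct sum of its intersections with the lines $\mc Ku_g$. It has the unitriangular basis $(a_g)$, so it equals $\bigoplus_gR'u_g$. In particular $j_\alpha\in R'$, that is, $c_\alpha\in\cO$.

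The category $\Rep_k(G)$ has finite global dimension. Indeed, tensoring a representation with the chain complex of the extended building gives a resolution, which is projective because $\ell$ is banal. Therefore $k\otimes_{\cO}\mc H$ has finite global dimension, and so does its central localization $D=\bigoplus_gk(Y)u_g$.

Suppose that $c_\alpha\in\mf m$. Let $D_0\subset D$ be the span of the arrows of length zero, and let $u=u_{(\ov P,1,P)}+u_{(P,1,\ov P)}$. Then $D=D_0\oplus D_0u$, $D_0u=uD_0$ and $u^2=0$. Right multiplication by $u$ gives an exact sequence
\[ 0\to Du\to D\to Du\to0. \]
Since $Du$ has finite projective dimension, it is projective. So the sequence splits, and $Du$ contains a non-zero idempotent. This contradicts $(Du)^2=0$.
\end{proof}

\subsection{Completion at a good character}
We regard a character $x:Y\to\cO^\times$ also as a homomorphism $R\to\cO$, and we write $\ov x$ for its reduction.

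\begin{definition}\label{def: good}
The character $x$ is \emph{good} if the following hold.
\begin{enumerate}
\item The characters $x$ and $\ov x$ have the same stabilizer $W_x$ in $\mc W$.
\item If $\alpha\in\Phi$ and $\theta\in\cO^\times$ is a zero or pole of $j_\alpha$ with $x(y_\alpha)\equiv\theta\pmod{\mf m}$, then $x(y_\alpha)=\theta$.
\end{enumerate}
\end{definition}

A character that is good for $G$ is good for every Levi subgroup containing $M$. Fix a good $x$, and let $I$ be the kernel of $x$ on $R^{\mc W}$. By (1), the kernels of the distinct points in the orbit of $x$ are pairwise comaximal in $R$. Their intersection is finitely generated and contains $IR$. Each element $r$ of the intersection is nilpotent modulo $IR$, because it is a root of $\prod_\gamma(T-\gamma r)$. So the $I$-adic completion $\widehat R$ is the product of the completions of $R$ at the points of the orbit.

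Let $S$ be the factor at $x$, with idempotent $\epsilon$. After renaming $y/x(y)$ as $y$, the ring $S$ is the completion of $\cO[Y]$ along its augmentation ideal. It is a power series ring over $\cO$, and we write $\mf a$ for its augmentation ideal. The group $W_x$ embeds in $W(M)$ and acts on $S$ through its linear action on $Y$. The elements
\[ h_\alpha=y_\alpha-y_\alpha^{-1}\in S \]
are permuted by $W_x$ up to sign. As $\ell$ is odd, $h_\alpha$ is a unit multiple of $y_\alpha-1$, and $S/h_\alpha S$ is a domain. By (2), Proposition \ref{prop: zeros} and Lemma \ref{lem: unit},
\begin{equation}\label{eq: jlocal}
j_\alpha\in S^\times h_\alpha^{n_\alpha},\qquad -2\leq n_\alpha\leq1.
\end{equation}

Let $\widehat{\mc H}=\widehat R\otimes_R\mc H$ be the $I$-adic completion of $\mc H$, and put $\mc A=\epsilon\widehat{\mc H}\epsilon$. The units $\rho_\gamma$ permute the idempotents of the factors of $\widehat R$ transitively. So $\mc A$ is Morita equivalent to $\widehat{\mc H}$.

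Let $\mc G_x\subset\mc G$ be the subgroupoid of arrows with $\gamma\in W_x$. We have $\epsilon u_g\epsilon=0$ for $g\notin\mc G_x$. For $g\in\mc G_x$ we continue to write $u_g$ for $\epsilon u_g$. Then
\[ \mc A\subset\bigoplus_{g\in\mc G_x}\Frac(S)\,u_g, \]
and we define triangular families as before, with $S$ in place of $R$.

\begin{lemma}\label{lem: localbasis}
The algebra $\mc A$ contains a triangular family, and every such family is an $S$-basis. In particular, $\mc A\cap\Frac(S)1_P=S\,1_P$.
\end{lemma}
\begin{proof}
Let $(b_g)$ be a triangular family in $\mc H$, and let $\epsilon_g$ be the idempotent of $\widehat R$ with $\epsilon u_g=u_g\epsilon_g$. The elements $\epsilon b_g\epsilon_g$ of $\epsilon\widehat{\mc H}$ are related to the $S$-basis $(\epsilon b_g)$ by a unitriangular matrix, so they also form a basis. Those with $\epsilon_g=\epsilon$ form a triangular basis of $\mc A$. Any other triangular family has unit determinant with respect to this one. The last assertion holds because $1_P$ belongs to a basis.
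\end{proof}

\subsection{Removing the parameters}
Put $\Lambda=\Z[1/2,\mu_{4N}]\subset\cO$. This subring of $\C$ depends only on $d$.

\begin{lemma}\label{lem: normalize}
After multiplying the $u_g$, for $g\in\mc G_x$, by elements of $S^\times$, the following hold.
\begin{enumerate}
\item Each $\omega(g',g)$ has the form $\zeta\prod_\alpha h_\alpha^{m_\alpha}$, with $\zeta\in\mu_{2N}$ and $m_\alpha\in\{0,n_\alpha\}$.
\item Let $g=(Q,1,P)$, where $P$ and $Q$ are separated only by $\alpha$. If $\mc G_x$ has no arrow of length zero from $P$ to $Q$, then $u_g\in\mc A$. Otherwise there is exactly one such arrow $g_0$, and
\[ u_g-\eta\,h_\alpha^{-1}u_{g_0}\in\mc A\qquad\text{for some }\eta\in\mu_{4N}\cup\{0\}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq: cocycle} and \eqref{eq: jlocal}, $\omega$ is a $2$-cocycle of $\mc G_x$ with values in $S^\times\prod_\alpha h_\alpha^{\Z}$. The quotient of this group by the $W_x$-stable subgroup $\pm\prod_\alpha h_\alpha^{\Z}$ is
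\[ (\cO^\times/\{\pm1\})\times(1+\mf a). \]
The groupoid $\mc G_x$ is connected, so its cohomology is that of $W_x$ and is killed by $N$ in positive degrees. The group $1+\mf a$ is uniquely $N$-divisible, so it contributes nothing to $H^2$. The group $\cO^\times/\{\pm1\}$ is divisible, so every class in its $H^2$ comes from its $N$-torsion $\mu_{2N}/\{\pm1\}$. Rescaling the $u_g$ changes $\omega$ by an arbitrary coboundary with values in $S^\times$. This proves (1).

The first case of (2) follows from Lemma \ref{lem: localbasis}. In the second case, $g_0=(Q,s,P)$ is unique because $W(M)$ acts freely on $\mc P$. Put $h=h_\alpha$. The involution $s$ sends $h$ to $-h$ and acts trivially on $S/hS$. The element $\tau=u_{g_0}^{-1}u_g$ satisfies
\[ \tau r=s(r)\tau\quad(r\in S),\qquad \tau^2=\zeta h^{n_\alpha}1_P\quad\text{with }\zeta\in\mu_{2N}. \]
We now omit $1_P$ from the notation. By Lemma \ref{lem: localbasis}, there is $\beta\in\Frac(S)$ such that $T=\tau+\beta h^{-1}$ lies in $\mc A$. Since $Th+hT=2\beta$, the same lemma shows that $\beta\in S$. Then $\beta'=(\beta-s\beta)/h$ lies in $S$, and so
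\[ T^2-\beta'T=\zeta h^{n_\alpha}+\beta\,s(\beta)\,h^{-2} \]
lies in $\mc A\cap\Frac(S)=S$. Multiply by $h^2$ and reduce modulo $h$. We get $\beta^2\equiv-\zeta$ if $n_\alpha=-2$, and $\beta^2\equiv0$ otherwise. As $S/hS$ is a domain, $\beta\equiv\eta\pmod h$ for some $\eta\in\mu_{4N}\cup\{0\}$. Hence $\tau+\eta h^{-1}\in\mc A$, and we multiply on the left by $u_{g_0}$.
\end{proof}

We can now prove the finiteness statement on which our theorems rest.

\begin{theorem}\label{thm: finitelist}
There is a finite set $\mc B(d)$ of $\Lambda$-algebras, each finitely generated as a $\Lambda$-module, with the following property. Let $F$ be any non-archimedean local field, let $\dim G\leq d$, and let $\ell\nmid N$ be banal. Let $\sigma$ be normalized, with reduction $\ov\sigma$, and let $x$ be good. Then there are $B_0\in\mc B(d)$ and a full subcategory $\mc C\subset\Rep_{\cO}(G)$, closed under subquotients and direct sums, such that:
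\begin{enumerate}
\item $\mc C$ is $\cO$-linearly equivalent to the category of right $\cO\otimes_\Lambda B_0$-modules, and finitely generated modules correspond to admissible representations;
\item the irreducible $E$-representations in $\mc C$ are the members of $\Irr(G,\sigma\otimes x)$, and the irreducible $k$-representations in $\mc C$ are the members of $\Irr(G,\ov\sigma\otimes\ov x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Rescale the $u_g$ as in Lemma \ref{lem: normalize}. For $g$ of length zero put $b_g=u_g$. For $g=(Q,1,P)$ of length one, let $b_g$ be the element in part (2) of that lemma. Write each remaining arrow of $\mc G_x$ as a composite of these whose lengths add, and let $b_g$ be the corresponding product. This is a triangular family, hence an $S$-basis of $\mc A$.

Let $S_0\subset S$ be the $W_x$-stable subring obtained from $\Lambda[Y]$ by inverting all the $1+y_\alpha$, and put $h=\prod_\alpha h_\alpha$. By Lemma \ref{lem: normalize}, $\bigoplus_gS_0[1/h]u_g$ is a ring, and $(b_g)$ is a basis of it over $S_0[1/h]$. The maps $S_0/(y_\alpha-1)\to S/(y_\alpha-1)$ are injective, so $S_0[1/h]\cap S=S_0$. Therefore
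\[ B_1:=\mc A\cap\bigoplus_gS_0[1/h]u_g=\bigoplus_gS_0\,b_g \]
is a ring, and $\mc A=S\otimes_{S_0}B_1$.

The set $\mf b=S_0^{W_x}\cap\mf a$ is central in $\mc A$. Put $B_0=B_1/\mf bB_1$. For $y\in Y$, the element $y-1$ is a root of $\prod_{w\in W_x}(T-wy+1)$, so it is nilpotent modulo $\mf bS_0$. It follows that $B_0$ is finite over $\Lambda$, and that
\[ \mc A/\mf b\mc A=\cO\otimes_\Lambda B_0. \]
The algebra $B_0$ is determined by the data of Lemma \ref{lem: bounded}, the subgroup $W_x\subset W(M)$, the cocycle $\omega$ and the constants $\eta$. By Lemma \ref{lem: normalize}, there are finitely many possibilities for all of these. This defines $\mc B(d)$.

Under Morita equivalence, $\mf b\mc A$ corresponds to a two-sided ideal of $\widehat{\mc H}$ that contains a power $I^n$. The quotient by this ideal is thus a quotient of $\mc H$. Let $\mc C$ be the subcategory of the block corresponding to its modules. A finitely generated module corresponds to a quotient of a finite sum of copies of $\Pi/I^n\Pi$, which is admissible. This proves (1).

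We prove (2) over $E$; the proof over $k$ is the same. Since $R^{\mc W}$ is central, $I$ kills the module
\[ \Hom_G(\Pi,i_P(\sigma\otimes x))=E\otimes_{R,x}1_P\mc H. \]
If $V$ is a simple subquotient of this module, then $V\epsilon$ is a simple module over $E\otimes_{\cO}\mc A$. The central elements in $\mf b$ act on it nilpotently, hence by zero. So the corresponding representation lies in $\mc C$. Conversely, let $\pi\in\mc C$ be irreducible and let $V=\Hom_G(\Pi,\pi)$. Some $V\epsilon1_P$ is non-zero, and it contains a non-zero vector killed by $\mf a$. This vector is a non-zero map $i_P(\sigma\otimes x)\to\pi$.

Finally, the set of irreducible subquotients of $i_P(\sigma\otimes x)$ does not depend on $P$. The same is true of its reduction, by the Brauer--Nesbitt principle \cite{Vig}.
\end{proof}

\section{Proof of Theorems \ref{thm: main} and \ref{thm: bijection}}\label{s: proof}

We say that $\ell$ is \emph{large} if the order of $q$ modulo $\ell$ exceeds a constant $C(d)$, which we increase finitely many times in this section and the next. A large prime is itself greater than $C(d)$. By Lemma \ref{lem: bounded}, we may assume that large primes are banal and do not divide $N$.

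\subsection{Good lifts}
Fix a basis of $Y$ for each of the isomorphism classes in Lemma \ref{lem: bounded}. Let $\mc Y\subset Y$ be the finite set consisting of the $y_\alpha$ and the elements $w(y)/y$, for $w\in W(M)$ and $y$ in the basis. Consider the following condition on $x:Y\to\cO^\times$:
\begin{equation}\label{eq: nocongruence}
y\in\mc Y,\quad\theta\in\Gamma_N,\quad x(y)\equiv\theta\pmod{\mf m}\qquad\Longrightarrow\qquad x(y)=\theta.
\end{equation}
It implies that $x$ is good. Indeed, $(w,\chi)$ fixes $x$ if and only if $x(w(y)/y)=\chi(wy)$ for each basis element $y$, and $\chi(wy)\in\mu_N$. This gives part (1) of Definition \ref{def: good}. Part (2) follows from Proposition \ref{prop: zeros}.

\begin{lemma}\label{lem: goodlift}
If $\ell$ is large, then every character $\ov x:Y\to k^\times$ has a good lift.
\end{lemma}
\begin{proof}
Let $(y_i,\theta_i)$ be the list of all pairs in $\mc Y\times\Gamma_N$ such that $\theta_i$ reduces to $\ov x(y_i)$. There are finitely many possibilities for the family $(y_i)$. So the lattice of relations $\{(m_i):\prod_i y_i^{m_i}=1\}$ has a basis with bounded entries.

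For $(m_i)$ in this basis, $\prod_i\theta_i^{m_i}=\zeta q^{m/N}$ with $\zeta\in\mu_N$ and $m$ bounded, and this element is congruent to $1$. Taking $N$-th powers gives $q^m\equiv1\pmod\ell$. Hence $m=0$ if $\ell$ is large, and then $\zeta=1$ because $\ell\nmid N$. Thus $y_i\mapsto\theta_i$ defines a character $x_1$ of the subgroup $Y_1$ generated by the $y_i$.

Let $x_0$ be any lift of $\ov x$. The character $x_1/x_0$ of $Y_1$ takes values in the divisible group $1+\mf m$, so it extends to a character $x_2:Y\to1+\mf m$. Then $x=x_0x_2$ lifts $\ov x$ and satisfies \eqref{eq: nocongruence}.
\end{proof}

\subsection{Reduction at a good character}

\begin{proposition}\label{prop: reduction}
Let $\ell$ be large, $\sigma$ normalized and $x$ good. Then the members of $\Irr(G,\sigma\otimes x)$ have irreducible reduction, and reduction is a bijection onto $\Irr(G,\ov\sigma\otimes\ov x)$.
\end{proposition}
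\begin{proof}
Let $B_0\in\mc B(d)$. The quotient of $\ov{\Q}\otimes_\Lambda B_0$ by its radical is a product $\prod_i\mathrm{Mat}_{r_i}(\ov{\Q})$. For a sufficiently divisible even integer $N'$, the algebra $\ov{\Z}[1/N']\otimes_\Lambda B_0$ is torsion-free and maps onto $\prod_i\mathrm{Mat}_{r_i}(\ov{\Z}[1/N'])$. The kernel lies in the radical, so it is nilpotent. As $\mc B(d)$ is finite, one $N'$ works for all $B_0$. Taking $C(d)\geq N'$, we obtain a surjection with nilpotent kernel
\[ \cO\otimes_\Lambda B_0\longrightarrow\prod_i\mathrm{Mat}_{r_i}(\cO). \]
Hence the simple modules over $E$ are the $E^{r_i}$ and the simple modules over $k$ are the $k^{r_i}$, in each case without repetition.

Now let $B_0$ and $\mc C$ be given by Theorem \ref{thm: finitelist}, and let $\pi_i\in\mc C$ correspond to $\cO^{r_i}$. An $\cO$-linear equivalence preserves torsion-freeness and commutes with $-\otimes_{\cO}E$ and $-\otimes_{\cO}k$. So $\pi_i$ is a lattice in $\pi_i\otimes E$. By part (2) of that theorem, the $\pi_i\otimes E$ enumerate $\Irr(G,\sigma\otimes x)$, and the $\pi_i\otimes k$ enumerate $\Irr(G,\ov\sigma\otimes\ov x)$.
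\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: bijection} and \ref{thm: main}]
By Theorem \ref{thm: banal} (1), the cuspidal representation $\ov\sigma$ has a lift. The group $Z_M$ acts on this lift by an $\cO^\times$-valued character, which extends to a character $x_0:Y\to\cO^\times$. So the lift has the form $\sigma_0\otimes x_0$ with $\sigma_0$ normalized. By Lemma \ref{lem: goodlift}, there is a good character $x$ with $\ov x=\ov x_0$. It is also good for each Levi subgroup $L\supset M$. Applying Proposition \ref{prop: reduction} to $L$ shows that $\sigma=\sigma_0\otimes x$ has the properties required in Theorem \ref{thm: bijection}.

Every irreducible $k$-representation of $G$ belongs to $\Irr(G,\ov\sigma)$ for some cuspidal pair $(M,\ov\sigma)$ \cite[II.2]{Vig}. So Theorem \ref{thm: main} follows.
\end{proof}

\section{Applications}\label{s: applications}

\subsection{Parabolic induction}
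Theorem \ref{thm: bijection} reduces the decomposition of any representation induced from an irreducible one to the same question over $\C$.

\begin{corollary}
Let $G$ and $\ell$ be as in Theorem \ref{thm: main}. Let $Q$ be a parabolic subgroup with Levi factor $L$, and let $\ov\tau$ be an irreducible $k$-representation of $L$. Then $\ov\tau$ has a lift $\tau$ such that reduction is a bijection from the irreducible constituents of $i_Q\tau$ to those of $i_Q\ov\tau$, preserving multiplicities. In particular, $i_Q\tau$ and $i_Q\ov\tau$ have the same length.
\end{corollary}
\begin{proof}
Choose $(M,\ov\sigma)$ with $\ov\tau\in\Irr(L,\ov\sigma)$, and let $\sigma$ be given by Theorem \ref{thm: bijection} for $G$. Let $\tau\in\Irr(L,\sigma)$ be the lift of $\ov\tau$. The constituents of $i_Q\tau$ lie in $\Irr(G,\sigma)$, so distinct constituents have distinct irreducible reductions. We conclude because reduction commutes with $i_Q$.
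\end{proof}

\subsection{Discrete series}

\begin{proof}[Proof of Theorem \ref{thm: discrete}]
Let $\pi$ be integral and essentially square-integrable. Embed it in $i_P(\sigma\otimes x)$ with $\sigma$ normalized. By Theorem \ref{thm: integrality}, $x$ takes values in $\cO^\times$. By Proposition \ref{prop: reduction}, it suffices to verify \eqref{eq: nocongruence}.

Let $\Phi_x$ be the set of $\alpha\in\Phi$ such that $j_\alpha$ vanishes at $x$. We claim that the $y_\alpha$ with $\alpha\in\Phi_x$ span $V=((M\cap G^\circ)/M^\circ)\otimes\mathbb R$. This is known (cf.\ \cite{Hei04}), and we recall the argument.

If $\alpha\notin\Phi_x$, then the induction of $\sigma\otimes x$ to $M_\alpha$ is either irreducible or a twist of a unitary representation \cite[\S5.4]{Sil79}. So it is semisimple, and its isomorphism class does not depend on the parabolic subgroup. Hence $\pi$ embeds in $i_Q(\sigma\otimes x)$ for every $Q\in\mc P$ that is not separated from $P$ by a wall in $\Phi_x$. If the claim fails, there is a non-zero $v\in V$ lying on all the walls in $\Phi_x$. Each of $v$ and $-v$ then lies in the closed contracting chamber of such a $Q$. Casselman's criterion gives $\langle\log|x|,v\rangle<0$ and $\langle\log|x|,-v\rangle<0$, a contradiction.

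The set $\mc Y$ lies in $V$. By the claim and Lemma \ref{lem: bounded}, a bounded positive power of each $y\in\mc Y$ is a monomial with bounded exponents in the $y_\alpha$, $\alpha\in\Phi_x$. For these $\alpha$ we have $x(y_\alpha)\in\Gamma_N$. So $x(\mc Y)\subset\Gamma_{N''}$ for a bounded multiple $N''$ of $N$. If $\ell$ is large, distinct elements of $\Gamma_{N''}$ are incongruent modulo $\mf m$. This proves \eqref{eq: nocongruence}.
\end{proof}

\end{document}
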